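\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Gr}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\var}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tu}{\widetilde u}
\newcommand{\tv}{\widetilde v}

\title{On the symmetry of the second eigenfunctions\\ of the $p$-Laplacian on a disc and on a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $p>1$, each second eigenfunction of the $p$-Laplacian on a disc is odd with respect to a diameter. Thus the second eigenvalue is the first eigenvalue of the half-disc, and its eigenfunction is unique up to rotations and multiples. This settles the planar case of a conjecture of Anoop, Dr\'abek and Sasi. On a ball in $\R^N$, $N\ge2$, we show for every $p>1$ that all second eigenfunctions are axially symmetric and monotone in the polar angle, and we prove the conjecture for $p$ close to $2$.
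\end{abstract}

\section{Introduction}

Let $B$ denote the open unit ball of $\R^N$, $N\ge 2$, and let $1<p<\infty$. We study the problem
\begin{equation}\label{evp}
-\Delta_p u=\la|u|^{p-2}u\quad\text{in }B,\qquad u=0\quad\text{on }\pa B,
\end{equation}
where $\Delta_pu=\dv(|\Gr u|^{p-2}\Gr u)$ and solutions are understood weakly in $W^{1,p}_0(B)$. The least eigenvalue $\la_1$ is isolated, and there is a least eigenvalue $\la_2>\la_1$. The eigenfunctions of $\la_2$ are called second eigenfunctions.

There is a natural candidate for them. Put $B^+=\{x\in B:x_1>0\}$ and $\sigma(x)=(-x_1,x_2,\dots,x_N)$. Let $\tau_1$ be the first eigenvalue of $B^+$, and let $\Psi_1$ be the odd extension to $B$ of a positive first eigenfunction of $B^+$. Then $(\tau_1,\Psi_1)$ is an eigenpair of \eqref{evp}, see \cite{ADS}, and so $\la_2\le\tau_1$. When $p=2$, separation of variables shows that $\la_2=\tau_1$ and that the second eigenfunctions are the rotated multiples of $\Psi_1$.

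For $p\neq2$, the second eigenfunctions on the disc were shown to be nonradial by Parini \cite{Parini} for $p$ near $1$, and by Benedikt, Dr\'abek and Girg \cite{BDG}, with computer assistance, for all $p$. Anoop, Dr\'abek and Sasi \cite{ADS} proved nonradiality for all $N$ and $p$. They conjectured \cite[Remark 4.2]{ADS} that the nodal set reaches $\pa B$ and, more precisely, that $\la_2=\tau_1$ and the nodal domains are half-balls. The first conjecture was proved by Bobkov and Kolonitskii \cite{BK}; see \cite{Bobkov} for a recent extension to other domains. Audoux, Bobkov and Parini \cite{ABP} proved that the Ljusternik--Schnirelman eigenvalues satisfy
\begin{equation}\label{abp}
\la_2=\mu_2\le\dots\le\mu_{N+1}\le\tau_1 .
\end{equation}
To our knowledge, the equality $\la_2=\tau_1$ has not been established for any $p\ne2$. Our main result is the following.

\begin{theorem}\label{T1}
Let $N=2$ and $1<p<\infty$. Then $\la_2=\tau_1$, and every second eigenfunction has the form $c\,\Psi_1\circ R$ with $c>0$ and $R$ a rotation. In particular, its nodal set is a diameter.
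\end{theorem}

The first step of the proof works in every dimension. It determines the symmetry group of each second eigenfunction, and so it strengthens the results of \cite{ADS} and \cite{BK} for the ball. We write $g_u=-\pa u/\pa\nu$ for the inner normal derivative on $\pa B$.

\begin{theorem}\label{T2}
Let $N\ge2$, $1<p<\infty$, and let $u$ be a second eigenfunction. There is a unit vector $e$ such that
\[
u(x)\ge u(y)\quad\text{whenever }|x|=|y|\text{ and }x\cdot e\ge y\cdot e .
\]
Moreover, $g_u(e)>0>g_u(-e)$.
\end{theorem}

For $N\ge3$ we obtain the conjecture on an interval of exponents. The other exponents remain open; see Remark \ref{open}.

\begin{theorem}\label{T3}
For each $N\ge3$ there is $\var_N>0$ such that the conclusions $\la_2=\tau_1$ and $u=c\,\Psi_1\circ R$ of Theorem \ref{T1} hold whenever $|p-2|<\var_N$.
\end{theorem}

By \eqref{abp}, in the situations of Theorems \ref{T1} and \ref{T3} we also have $\mu_2=\dots=\mu_{N+1}=\tau_1$.

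The symmetry in Theorem \ref{T2} is known as foliated Schwarz symmetry. We use polarization of sign-changing functions, as developed by Bartsch, Weth and Willem \cite{BWW} and applied to \eqref{evp} in \cite{BK}. Symmetrization produces \emph{one} symmetric second eigenfunction. To treat all of them without a strong comparison principle, we prove a continuation lemma based on the Morse--Sard theorem of \cite{BKK}.

For Theorem \ref{T1} we examine the nodal domains of $u+u\circ\sigma$. Minimality forces them to meet one coordinate axis, and the conservation law given by rotations forces those which are adjacent to $\pa B$ to meet the other. Planar topology then fixes the sign of the normal derivative of $u+u\circ\sigma$, and the conservation law given by translations makes it vanish. In the linear case, nodal topology was combined with boundary identities by Lin \cite{Lin}.

Section 2 collects the known facts that we need. Theorems \ref{T2} and \ref{T1} are proved in Sections 3 and 4. Section 5 contains the proof of Theorem \ref{T3} and the remaining open problems.

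\section{Preliminary}

We write $u^\pm=\max\{\pm u,0\}$, $f(s)=|s|^{p-2}s$, $V(\xi)=|\xi|^{p-2}\xi$, and
\[
E(\phi)=\int_B\big(|\Gr\phi|^p-\la_2|\phi|^p\big)\,dx .
\]
A nodal domain of a continuous function is a component of the set where it does not vanish.

\begin{proposition}\label{basic}
\begin{itemize}
\item[\rm(i)] On a bounded domain, the minimizers of the Rayleigh quotient are the multiples of a single positive function \cite{Lindqvist}. The restriction of an eigenfunction to a nodal domain is such a minimizer.
\item[\rm(ii)] A second eigenfunction has exactly two nodal domains, $\{u>0\}$ and $\{u<0\}$ \cite{CFG}.
\item[\rm(iii)] A second eigenfunction has zeros in $B$ arbitrarily close to $\pa B$ \cite[Theorem 1.1]{BK}.
\item[\rm(iv)] Let $\phi,\psi\in W^{1,p}_0(B)\setminus\{0\}$ be nonnegative, with $\phi\psi=0$, $E(\phi)\le0$ and $E(\psi)\le0$. Then $\phi-b\psi$ is a second eigenfunction for some $b>0$. In particular, $E(\phi)=E(\psi)=0$. See \cite[Lemma 1.1]{Bobkov} and \cite{BK}.
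\end{itemize}
\end{proposition}

Eigenfunctions belong to $C^{1,\alpha}(\overline B)$ \cite{Lieberman}. The strong maximum principle and Hopf's lemma hold for nonnegative $p$-superharmonic functions \cite{Vazquez}. Where the gradient does not vanish, classical elliptic theory gives more.

\begin{proposition}\label{reg}
Let $u,v$ be eigenfunctions for the same eigenvalue $\la$.
\begin{itemize}
\item[\rm(i)] If $x_0\in\overline B$ and $\Gr u(x_0)=\Gr v(x_0)\ne0$, then near $x_0$ the function $w=u-v$ is $C^2$ up to the boundary and satisfies
\begin{equation}\label{diff}
-\dv(A\Gr w)=\la\big(f(u)-f(v)\big),\qquad A=\int_0^1DV(\Gr v+s\Gr w)\,ds ,
\end{equation}
where $A$ is $C^1$ and uniformly elliptic. The classical strong maximum principle and Hopf lemma apply to $w$ on any subdomain of this neighbourhood where $w\ge0$.
\item[\rm(ii)] The function $u$ is real analytic on $\{u\ne0,\ \Gr u\ne0\}$. If $G$ is a component of this set and $v=u$ on a nonempty open subset of $G$, then $v=u$ on $G$.
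\end{itemize}
\end{proposition}

\begin{proof}
The equation is nondegenerate near the points in question, so Schauder theory and the analyticity theorem for elliptic equations apply. Since $f$ is increasing, $w$ is a supersolution of $-\dv(A\Gr\,\cdot)$ where $w\geq 0$. For (ii), consider the set of points of $G$ near which $v=u$. At a limit point of this set in $G$, the values and gradients of $u$ and $v$ agree, so both functions are analytic nearby. Hence the set is open and closed in $G$.
\end{proof}

We shall use the Pohozaev identity for $C^1$ solutions \cite{DMS}. For an eigenpair $(\la,u)$ put
\[
T_u=V(\Gr u)\otimes\Gr u-\tfrac1p\big(|\Gr u|^p-\la|u|^p\big)I .
\]
For $C^1$ vector fields $X$ on $\overline B$, and by approximation for Lipschitz ones,
\begin{equation}\label{poh}
\int_BT_u:DX\,dx=\frac{p-1}{p}\int_{\pa B}|g_u|^p\,X\cdot\nu\,dS .
\end{equation}
The choices $X=x$ and $X=e$, a constant vector, give
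\begin{equation}\label{poh2}
g_u\not\equiv0,\qquad\int_{\pa B}|g_u|^p\,x\cdot e\,dS=0 .
\end{equation}
We also need two theorems about functions of two variables.

\begin{proposition}\label{planar}
Let $O\subset\R^2$ be open.
\begin{itemize}
\item[\rm(i)] The critical values of a function in $C^1(O)\cap W^{2,1}_{\rm loc}(O)$ form a null set \cite{BKK}.
\item[\rm(ii)] Let $O$ be connected, let $A$ be bounded and uniformly elliptic, and let $c\in L^s(O)$ for some $s>1$. A weak solution of $-\dv(A\Gr w)=cw$ that vanishes on a nonempty open set vanishes in $O$ \cite{Alessandrini}.
\end{itemize}
\end{proposition}

The next estimate is a local form of one due to Damascelli and Sciunzi \cite{DS}.

\begin{lemma}\label{hess}
Let $(\la,u)$ be an eigenpair. Then $u\in W^{2,1}_{\rm loc}(\{u\ne0\})$. If $p\ge3/2$ and $\eta\in C_c^\infty(\{u\neq0\})$, then $\Gr u\ne0$ a.e.\ in $\{u\ne0\}$ and
\begin{equation}\label{neg}
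\int_B\eta^2|\Gr u|^{3/2-p}\,dx\le C .
\end{equation}
Here $C$ depends only on $N$, $\eta$, upper bounds for $p$, $\la$ and $\|u\|_{C^1}$, and positive lower bounds for $\la$ and $\min_{\operatorname{supp}\eta}|u|$.
\end{lemma}

\begin{proof}
Let $Z=\{\Gr u=0\}$. On $\{u\ne0\}\setminus Z$, the derivative $u_i=\pa_iu$ solves
\[
-\dv\big(DV(\Gr u)\Gr u_i\big)=\la f'(u)u_i .
\]
Test this with $\eta^2h(u_i)$, where $h(s)=\operatorname{sgn}(s)(|s|^{1/2}-\var)^+$. This test function is compactly supported outside $Z$, and $h(s)^2\le2|s|^{3/2}h'(s)$. By Young's inequality,
\[
\int\eta^2h'(u_i)|\Gr u|^{p-2}|\Gr u_i|^2\le C\int|\Gr u|^{p-1/2}|\Gr\eta|^2+C\int\eta^2|u|^{p-2}|\Gr u|^{3/2}.
\]
Letting $\var\to0$ and summing over $i$, we get, for every $p>1$,
\begin{equation}\label{wt}
\int_{B\setminus Z}\eta^2|\Gr u|^{p-5/2}|D^2u|^2\le C .
\end{equation}
The equation gives $1\le C|\Gr u|^{p-2}|D^2u|$ on $\operatorname{supp}\eta\setminus Z$. Hence both $\eta^2|D^2u|$ and $\eta^2|\Gr u|^{3/2-p}$ have bounded integrals over $B\setminus Z$. It follows that the truncations $\operatorname{sgn}(u_i)(|u_i|-\var)^+$ converge in $W^{1,1}_{\rm loc}(\{u\ne0\})$, which proves the first claim.

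If $p\ge3/2$, then $2p-4\ge p-5/2$. In the same way, \eqref{wt} then gives $V(\Gr u)\in W^{1,2}_{\rm loc}(\{u\ne0\})$. The divergence of this field vanishes a.e.\ on its zero set $Z$, so $Z\cap\{u\ne0\}$ is null.
\end{proof}

\section{Axial symmetry of the second eigenfunctions}

For a unit vector $e$, let $O_e$ be the group of orthogonal maps fixing $e$. We begin with the continuation lemma.

\begin{lemma}\label{cont}
Let $u$ and $\tu$ be second eigenfunctions, and suppose that $g_u(e)>0$. Let $G$ be the component of $\{u>0,\ \Gr u\ne0\}$ containing the points $re$ with $r<1$ close to $1$. Assume that $G$ and $u|_G$ are invariant under $O_e$. If $\tu=u$ on a nonempty open subset of $G$, then $\tu^+=u^+$, and $\tu^-$ is a multiple of $u^-$.
\end{lemma}

\begin{proof}
By Proposition \ref{reg}(ii), $\tu=u$ on $G$. The set $Y=\pa G\cap\{u>0\}$ consists of critical points of $u$, and we claim that $u(Y)$ is null. By Lemma \ref{hess} and Fubini's theorem, there is an open half-plane $\Pi$, bounded by the axis $\R e$, such that the restriction of $u$ to $\Pi\cap\{u>0\}$ belongs to $W^{2,1}_{\rm loc}$. By invariance, $u(Y)=u(Y\cap\overline\Pi)$. The claim follows from Proposition \ref{planar}(i) on $\Pi$ and from Sard's theorem for $C^1$ functions on the axis.

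Fix $x_0=r_0e$ such that $r\mapsto u(re)$ has negative derivative on $[r_0,1]$. Take $t\in(0,u(x_0))\setminus u(Y)$. Then $G\cap\{u=t\}$ is a compact smooth hypersurface. Let $\Sigma_t$ be its component that meets the segment $[x_0,e]$. By the Jordan--Brouwer theorem, $\Sigma_t$ is the boundary of a domain $K_t\Subset B$.

The set $\{u<0\}$ is connected and misses $\Sigma_t$. Suppose that it lies in $K_t$. Then $u\ge0$ in a spherical shell adjacent to $\pa B$, and so $u>0$ there by the strong maximum principle. This contradicts Proposition \ref{basic}(iii). Therefore $u\ge0$ in $K_t$. Being $p$-superharmonic and nonconstant there, $u$ satisfies $u>t$ in $K_t$. As $[x_0,e]$ crosses $\Sigma_t$ transversally, $K_t$ is the component of $\{u>t\}$ containing $x_0$.

Since $\tu=u$ on $G$, the same argument shows that $K_t$ is the component of $\{\tu>t\}$ containing $x_0$. Letting $t\to0$ and using Proposition \ref{basic}(ii), we obtain $\{u>0\}=\{\tu>0\}$. Then $\tu^+=u^+$ by Proposition \ref{basic}(i).

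Finally, put $\chi=((u^-)^p+(\tu^-)^p)^{1/p}$. H\"older's inequality gives $|\Gr\chi|^p\le|\Gr u^-|^p+|\Gr\tu^-|^p$, so $E(\chi)\le0$. By Proposition \ref{basic}(iv), some $u^+-b\chi$ is a second eigenfunction. Thus $\{\chi>0\}$ is a domain whose first eigenvalue is $\la_2$. Both $u^-$ and $\tu^-$ minimize the Rayleigh quotient on it, so they are proportional.
\end{proof}

Let $H$ be an open half-space with $0\in\pa H$, and let $\sigma_H$ be the reflection in $\pa H$. The polarization $u^H$ equals $\max\{u,u\circ\sigma_H\}$ in $H$ and $\min\{u,u\circ\sigma_H\}$ outside $H$. Polarization preserves $\|u^\pm\|_p$ and $\|\Gr u^\pm\|_p$; see \cite{BWW,BK}. Hence, if $u$ is a second eigenfunction, then by Proposition \ref{basic}(iv) so is
\[
u_H=(u^H)^+-b_H(u^H)^-
\]
for some $b_H>0$.

\medskip
\noindent{\bf Proof of Theorem \ref{T2}.}
The statement is unchanged if $(u,e)$ is replaced by $(-u,-e)$. By \eqref{poh2}, we may therefore assume that $\max g_u>0$. As $r\to1$, we have $u(r\omega)/(1-r)\to g_u(\omega)$ uniformly in $\omega\in\pa B$. So the maximum points of $u$ on $\{|x|=r\}$ accumulate only at maximum points of $g_u$. Choose such a point $x_0=r_0e$ with $r_0$ so close to $1$ that $r\mapsto u(re)$ has negative derivative on $[r_0,1]$. Let $G$ be the component of $\{u>0,\ \Gr u\ne0\}$ containing $x_0$.

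Let $e\in H$. Near $x_0$ we have $u_H=\max\{u,u\circ\sigma_H\}\ge u$, with equality at $x_0$. Thus $\Gr u_H(x_0)=\Gr u(x_0)\ne0$. By Proposition \ref{reg}, $u_H=u$ near $x_0$, and then on $G$. In other words, $u^H=u$ on $G$.

By continuity, the last equality also holds when $e\in\pa H$. Applying it to both half-spaces bounded by $\pa H$, we find $u=u\circ\sigma_H$ on $G$. So $\sigma_H(G)$ is a connected subset of $\{u>0,\ \Gr u\ne0\}$ containing $x_0$, and hence $\sigma_H(G)=G$. These reflections generate $O_e$.

We can now apply Lemma \ref{cont} to $\tu=u_H$, for any $H$ containing $e$. Since $\|(u^H)^-\|_p=\|u^-\|_p$, it gives $u^H=u$ in $B$. If $|x|=|y|$ and $x\cdot e>y\cdot e$, the choice $H=\{z:z\cdot(x-y)>0\}$ yields $u(x)\ge u(y)$. The case $x\cdot e=y\cdot e$ follows by continuity.

In particular, $g_u$ is a nondecreasing function of $x\cdot e$, and $g_u(e)>0$. If $g_u(-e)\ge0$, then \eqref{poh2} forces $g_u$ to be a positive constant. Then $u>0$ near $\pa B$, contrary to Proposition \ref{basic}(iii). \qed

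\section{Antisymmetry of the second eigenfunctions on the disc}

Let $u$ be a second eigenfunction, rotated so that $e=e_1$ in Theorem \ref{T2}. Then $u=u(r,\theta)$, where $r=|x|$ and $\theta\in[0,\pi]$ is the angle between $x$ and $e_1$, and $u$ is nonincreasing in $\theta$. We set
\[
v=-u\circ\sigma,\qquad w=u-v,\qquad d(\theta)=g_u(\theta)-g_v(\theta)=g_u(\theta)+g_u(\pi-\theta).
\]
The function $v$ is a second eigenfunction with the same monotonicity, and $u=-v\circ\sigma$. We may thus interchange $u$ and $v$, which reverses the signs of $w$ and $d$. Note that $w$ is even in each variable. The next three lemmas hold for every $N\ge2$.

\begin{lemma}\label{half}
If $\{u>0\}\subset B^+$, then $\la_2=\tau_1$ and $u$ is a positive multiple of $\Psi_1$. In particular, this holds if $w\equiv0$.
\end{lemma}

\begin{proof}
The Rayleigh quotient of $u^+\in W^{1,p}_0(B^+)$ equals $\la_2\le\tau_1$. So $\la_2=\tau_1$ and $u^+=a\Psi_1^+$. Then $\{u<0\}\subset\sigma(B^+)$, and likewise $u^-=b\Psi_1^-$. Since $u\in C^1$ and $\Gr\Psi_1(0)\ne0$ by Hopf's lemma, $a=b$. If $w\equiv0$, then $u(r,\pi/2)=0$, and monotonicity gives $\{u>0\}\subset B^+$.
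\end{proof}

\begin{lemma}\label{crit}
If $d$ does not change sign, then $w\equiv0$.
\end{lemma}

\begin{proof}
We may assume that $d\ge0$. Together with the monotonicity of $g_u$, this gives
\[
g_u(\theta)\ge|g_u(\pi-\theta)|\qquad\text{for }0\le\theta\le\pi/2 .
\]
By \eqref{poh2}, equality holds for all these $\theta$. Since $g_u(0)>0>g_u(\pi)$, we conclude that $d(\theta)=0$ for small $\theta$.

Take $P\in\pa B$ with a small positive polar angle. Near $P$, both $u$ and $v$ are comparable to $1-r$, and $w=|\Gr w|=0$ on $\pa B$. So \eqref{diff} reads $-\dv(A\Gr w)=cw$ with
\[
0\le c\le C(1-r)^{\min\{p-2,0\}} .
\]
In particular, $c\in L^s$ for some $s>1$. In the two variables $x_1$ and $\rho=r\sin\theta$, the equation keeps this form, with the coefficients multiplied by $\rho^{N-2}$. Extend $w$ and $c$ by zero outside $B$, and extend $A$ by the identity. The extension of $w$ is a weak solution in a full planar neighbourhood of $P$, so it vanishes there by Proposition \ref{planar}(ii). Lemma \ref{cont} now gives $v^+=u^+$. This means that $u^-\circ\sigma=u^+$, that is, $w\equiv0$.
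\end{proof}

\begin{lemma}\label{vert}
Every nodal domain of $w$ meets the hyperplane $\{x_1=0\}$.
\end{lemma}

\begin{proof}
Suppose that a nodal domain $D$ does not. We may assume that $w>0$ in $D$ and $D\subset B^+$. If $v(r,\theta)<0$ at a point of $D$, then $u(r,\pi-\theta)>0$, and monotonicity gives
\[
w(r,\theta')=u(r,\theta')+u(r,\pi-\theta')\ge2u(r,\pi-\theta)>0\qquad(\theta\le\theta'\le\pi/2).
\]
This would join $D$ to $\{x_1=0\}$. Hence $0\le v<u$ in $D$.

Exchange $u$ and $v$ on $D$, that is, put $\tu=u-w\mathbf 1_D$ and $\tv=v+w\mathbf 1_D$. These functions belong to $W^{1,p}_0(B)$, and
\[
\tv^-=v^-,\qquad \tv^+\ge v^+,\qquad E(\tu^+)+E(\tv^+)=E(u^+)+E(v^+)=0 .
\]
By Proposition \ref{basic}(iv), $E(\tv^+)$ cannot be negative. So $E(\tu^+)\le0$. Since $0\le\tu^+\le u^+$, Proposition \ref{basic}(i) on $\{u>0\}$ gives $\tu^+=cu^+$ for some $c\ge0$. The values in $D$ show that $c<1$. But $\tu=u$ outside $D$, so $\{u>0\}\subset D\subset B^+$. By Lemma \ref{half}, $w\equiv0$, a contradiction.
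\end{proof}

From now on $N=2$, and we write $P_\theta=(\cos\theta,\sin\theta)$. If $d(\theta)\ne0$, then all points of $B$ close to $P_\theta$ lie in one nodal domain of $w$. We denote it by $D(\theta)$.

\begin{lemma}\label{horiz}
Let $N=2$, $0<\theta_0<\pi$ and $d(\theta_0)\ne0$. Then $D(\theta_0)$ meets the axis $\{x_2=0\}$.
\end{lemma}

\begin{proof}
We may assume that $d(\theta_0)>0$. Suppose that $D=D(\theta_0)\subset\{x_2>0\}$. Let $K=(-x_2,x_1)$ and $u_\theta=K\cdot\Gr u$. In $D$ we have $w>0$, $u_\theta\le0$ and $v_\theta\le0$.

\smallskip
\emph{Step 1: if $y\in B\cap\pa D$ and $\Gr w(y)\ne0$, then $u_\theta(y)=v_\theta(y)=0$.}
Apply \eqref{poh} to $u$ and to $v$ with the Lipschitz field $X=\min\{w/\var,1\}\mathbf 1_D\,K$. The boundary terms vanish, since $K$ is tangent to $\pa B$. Also $T_u:DK=T_v:DK=0$, since $DK$ is antisymmetric. With $D_\var=D\cap\{w<\var\}$, we get
\[
\int_{D_\var}(T_uK-T_vK)\cdot\Gr w\,dx=0 .
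\]
Define
\[
Q(\xi,\eta)=\tfrac1p|\xi|^p-\tfrac1p|\eta|^p-V(\eta)\cdot(\xi-\eta),
\]
which is positive for $\xi\ne\eta$ by strict convexity. Using $K\cdot\Gr w=u_\theta-v_\theta$, we compute
\[
(T_uK-T_vK)\cdot\Gr w=u_\theta\,Q(\Gr v,\Gr u)+v_\theta\,Q(\Gr u,\Gr v)+\frac{\la_2}{p}\big(|u|^p-|v|^p\big)w_\theta .
\]
The last term is $O(\var)$ on $D_\var$, and $|D_\var|\to0$. The other two terms have the same sign, so
\begin{equation}\label{flux}
\lim_{\var\to0}\frac1\var\int_{D_\var}\Big(|u_\theta|\,Q(\Gr v,\Gr u)+|v_\theta|\,Q(\Gr u,\Gr v)\Big)dx=0 .
\end{equation}
Near $y$, the set $D$ is one side of the $C^1$ curve $\{w=0\}$. Hence $D_\var$ has area at least $c\var$ in each fixed small neighbourhood of $y$. The continuous integrand in \eqref{flux} must therefore vanish at $y$, and this proves Step 1.

\smallskip
\emph{Step 2.} Let $(\alpha,\beta)\subset(0,\pi)$ be the maximal interval containing $\theta_0$ on which $d>0$. Then $D(\theta)=D$ for $\alpha<\theta<\beta$. We have $d(\alpha)=d(\beta)=0$; if $\alpha=0$ or $\beta=\pi$, this is because $D$ misses the axis. By monotonicity,
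\[
g_u(\alpha)\ge g_u(\theta_0)>g_v(\theta_0)\ge g_v(\beta)=g_u(\beta).
\]
So at one of the points $P_\alpha,P_\beta$, call it $P$, we have $\Gr u(P)=\Gr v(P)\ne0$. Let $W$ be the intersection of $B$ with a disc centred at $P$. We take the disc so small that Proposition \ref{reg}(i) applies and that $u$, $v$, $\Gr u$ and $\Gr v$ have no zeros in $W$.

The connected set $W$ meets $D$. It is not contained in $D$, for otherwise Hopf's lemma at $P$ would contradict $\Gr w(P)=0$. Hence $W$ meets $\pa D$, and there is a disc in $D\cap W$ whose boundary contains a point $y\in W\cap\pa D$. By Hopf's lemma, $\Gr w(y)$ is nonzero and normal to this disc. The point $y$ is not on $\{x_2=0\}$: there the normal would be vertical, while $\pa_2w=0$ by evenness.

By Step 1, the nonnegative functions $-u_\theta$ and $-v_\theta$ vanish at the interior point $y$ of the convex set $W\cap\{x_2>0\}$. On this set they solve the equations linearized at $u$ and at $v$, which are elliptic with smooth coefficients. By the strong maximum principle, they vanish throughout it. Consequently $g_u$ and $g_v$ are constant on the adjacent arc of $\pa B$. The closure of this arc contains $P$, so $d=0$ on it. This contradicts $d>0$ on $(\alpha,\beta)$.
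\end{proof}

\noindent{\bf Proof of Theorem \ref{T1}.}
By Lemmas \ref{half} and \ref{crit}, it suffices to show that $d$ does not change sign. Suppose that it does. As $d$ is continuous and $d(\theta)=d(\pi-\theta)$, there are $0<\theta_1<\theta_2<\pi/2$ with $d(\theta_1)d(\theta_2)<0$.

By Lemma \ref{vert}, there is a path from $P_{\theta_1}$ through $D(\theta_1)$ to the $x_2$-axis. By Lemma \ref{horiz}, there is a path from $P_{\theta_2}$ through $D(\theta_2)$ to the $x_1$-axis. Fold both paths into the closed quarter-disc by the map $(x_1,x_2)\mapsto(|x_1|,|x_2|)$, which leaves $w$ unchanged. Their endpoints alternate on the boundary of the quarter-disc, so the folded paths intersect. This is impossible, because their initial points are distinct points of $\pa B$ and, away from those points, $w$ has opposite strict signs on them. \qed

\section{Antisymmetry in higher dimensions}

Fix $N\ge3$ and a sequence $p_k\to2$. Let $u_k$ be second eigenfunctions for $p_k$, with $\|u_k\|_\infty=1$ and with $e=e_1$ in Theorem \ref{T2}. We pass to subsequences without further mention.

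The interior and boundary $C^{1,\alpha}$ estimates are uniform for $p$ in a compact subset of $(1,\infty)$; see \cite{Lieberman,Fan}. Moreover,
\[
\limsup\la_2(p_k)\le\limsup\tau_1(p_k)\le\tau_1(2)=\la_2(2).
\]
Thus $u_k\to U$ in $C^1(\overline B)$, where $U$ is a first or second eigenfunction of the Laplacian. By Theorem \ref{T2}, $g_{u_k}(\theta_k)=0$ for some $\theta_k$. So $U$ is not a first eigenfunction, and $\la_2(p_k)\to\la_2(2)$. It follows that
\[
U(x)=x_1\varphi(|x|),\qquad\varphi>0\text{ on }[0,1),\qquad\varphi(1)=0>\varphi'(1),
\]
and that $\theta_k\to\pi/2$. The only common zeros of $U$ and $\Gr U$ in $\overline B$ are the points of the equator $\Gamma=\pa B\cap\{x_1=0\}$.

\begin{lemma}\label{integ}
For large $k$, the integrals $\int_B\big(|u_k|^{-1/4}+|\Gr u_k|^{-1/4}\big)dx$ are bounded independently of $k$.
\end{lemma}

\begin{proof}
Near a point where $\Gr U\ne0$, a fixed directional derivative of $u_k$ is bounded below by a positive constant, and the bound follows by integrating along lines. Near a critical point where $U\ne0$, it follows from \eqref{neg}. It remains to treat a neighbourhood of $\Gamma$. We do so by an iteration of the improvement-of-flatness type.

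Regard $u_k$ as a function of $z=(s,t)=(1-r,\theta_k-\theta)$. Put $q(z)=st$ and $\omega_\varrho=\{|z|<\varrho,\ s>0\}$. We claim that there are $\kappa\in(0,1/4]$ and $\var>0$ with the following property, for all large $k$ and all small $\varrho$, independently of each other. If $m>0$ and $Y(z)=u_k(\varrho z)/m$ satisfies $|Y-q|\le\var$ in $\omega_1$, then, for some $b\in[1/2,2]$,
\begin{equation}\label{iter}
|\Gr Y-\Gr q|\le\frac\kappa8\ \text{ in }\omega_{1/2},\qquad
\Big|\frac{Y(\kappa z)}{b\kappa^2}-q(z)\Big|\le\var\ \text{ in }\omega_1 .
\end{equation}

First let $h$ be harmonic in $\omega_1$, with $h=0$ on $\{s=0\}$, $\Gr h(0)=0$ and $|h-q|\le\var$. Odd reflection and Taylor expansion give an absolute constant $C_0\ge1$ and a number $b$ such that, in $\omega_{1/2}$,
\[
|b-1|\le C_0\var,\qquad|h-bq|\le C_0\var|z|^3,\qquad|\Gr h-\Gr q|\le C_0\var .
\]
Choose $\kappa=1/(4C_0)$ and $\var=\kappa/(16C_0)$. Then $h$ satisfies \eqref{iter} with both right-hand sides halved.

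Suppose now that the claim fails along a sequence with $k\to\infty$ and $\varrho\to0$. The corresponding dilations of $u_k/m$ in $\R^N$ are locally bounded solutions of $-\Delta_{p_k}Y=\la_2(p_k)\varrho^{p_k}|Y|^{p_k-2}Y$, and they vanish on boundaries that become flat. They converge locally in $C^1$, up to the flat boundary, to a harmonic function $h$ of the two variables $s,t$. Since $g_{u_k}(\theta_k)=0$, we have $\Gr h(0)=0$. This contradicts the previous paragraph and proves the claim.

Near $\Gamma$ we have $U=|\varphi'(1)|\,(1-r)(\pi/2-\theta)$ up to terms of third order. So the hypothesis of the claim holds for all large $k$, with a fixed small $\varrho_0$ and $m_0=|\varphi'(1)|\varrho_0^2$. By induction it holds with
\[
\varrho_j=\kappa^j\varrho_0\qquad\text{and some}\qquad m_j\ge(\kappa^2/2)^jm_0 .
\]
Cover the set $\{\kappa/2\le|z|\le1/2,\ s>0\}$ by finitely many discs of radius $\kappa/16$ centred in it. By \eqref{iter}, on the part of each disc lying in $\omega_{1/2}$, a fixed directional derivative of $Y$ is at least $\kappa/4$. Hence $|Y|^{-1/4}+|\Gr Y|^{-1/4}$ has a uniformly bounded integral over this set. The region $\{\kappa\varrho_j/2\le|z|\le\varrho_j/2\}$ thus contributes at most
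\[
C\varrho_j^2m_j^{-1/4}\le C\big(2^{1/4}\kappa^{3/2}\big)^j
\]
to the integral in the lemma. These bounds are summable in $j$, and for large $k$ the regions cover a fixed neighbourhood of $\Gamma$ in $B$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T3}.}
Suppose that the theorem is false. By Lemma \ref{half}, there is a sequence as above such that, with $v_k=-u_k\circ\sigma$, we have $w_k=u_k-v_k\not\equiv0$. Subtracting the equations, we obtain
\begin{equation}\label{lin}
-\dv(A_k\Gr w_k)=\la_2(p_k)\,c_kw_k .
\end{equation}
Here $A_k$ is defined as in \eqref{diff}, and $c_k=(p_k-1)\int_0^1|v_k+sw_k|^{p_k-2}ds$. Put $a_k=(|\Gr u_k|+|\Gr v_k|)^{p_k-2}$. Elementary estimates give, with $C$ independent of $k$,
\[
C^{-1}a_kI\le A_k\le Ca_kI,\qquad0\le c_k\le C(|u_k|+|v_k|)^{p_k-2}.
\]
By Lemma \ref{integ}, for each $s<\infty$ the functions $a_k$, $1/a_k$ and $c_k$ are bounded in $L^s(B)$ for large $k$. Since $u_k,v_k\to U$ in $C^1$, we have $A_k\to I$, $a_k\to1$ and $c_k\to1$ almost everywhere. Hence these limits hold in every $L^s(B)$, $s<\infty$.

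Multiply $w_k$ by a constant so that $\int_Ba_k|\Gr w_k|^2=1$. By H\"older's inequality, $w_k$ is bounded in $W^{1,s}_0(B)$ for each $s<2$. So $w_k$ converges to some $w$ weakly in these spaces and strongly in $L^m(B)$ for some $m>2$. Also $\sqrt{a_k}\,\Gr w_k\rightharpoonup\Gr w$ in $L^2$, so $w\in W^{1,2}_0(B)$.

Passing to the limit in \eqref{lin} gives $-\Delta w=\la_2(2)w$. Testing \eqref{lin} with $w_k$ gives $\int_Bc_kw_k^2\ge1/C$, so $w\ne0$. Thus $w$ is a second eigenfunction of the Laplacian, and hence $w(-x)=-w(x)$. On the other hand, each $w_k$ is even in every variable. This contradiction completes the proof. \qed

\begin{remark}[Open problems]\label{open}
\leavevmode
\begin{enumerate}
\item We have not proved that $\la_2=\tau_1$ when $N\ge3$ and $|p-2|\ge\var_N$, and our argument gives no value for $\var_N$. By Lemmas \ref{half} and \ref{crit}, it would be enough to show that $d$ does not change sign. The missing step is Lemma \ref{horiz}. For $N\ge3$ the field $\pa_\theta$ does not generate isometries, and \eqref{flux} acquires a volume term whose sign we cannot control.
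\item Let $\gamma_2$ be the second radial eigenvalue. Theorem \ref{T1}, combined with the inequality $\la_2<\gamma_2$ of \cite{ADS}, proves $\tau_1<\gamma_2$ on the disc without computer assistance. The same inequality for all $N\ge3$ and $p>1$, a question raised in \cite{ABP}, would follow from a solution of the first problem.
\end{enumerate}
\end{remark}

\end{document}
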